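\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\cY{\mathcal Y}
\newcommand\Pp{\mathbb P}
\newcommand\lra{\longrightarrow}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Exmp}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Intersection graphs of Springer fibres for general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
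\maketitle

\begin{abstract}
Let $x$ be a nilpotent $n \times n$ matrix over an algebraically closed
field and let $\cB_x$ be its Springer fibre. The irreducible components of
$\cB_x$ are the vertices of a graph, in which two components are joined when
they meet in codimension one. In 1979 Kazhdan and Lusztig conjectured that
this is the graph of a left cell of the symmetric group. We show that the
conjecture is false for every $n \ge 12$, even if all weights and labels are
ignored. The graph of a left cell is bipartite, whereas the graph of $\cB_x$
contains a triangle for all but at most $12n^2$ Jordan types. Triangles occur
already for matrices with three Jordan blocks and for matrices with $x^3=0$.
Further, arbitrarily many components can have a divisor in common.

The components are constructed as families of filtered modules over a
polynomial ring. For our main series of examples we find their dimension by
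identifying the normal space to an orbit with a group of self-extensions.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of any characteristic, a vector space
$V$ of dimension $n$ over $k$, and a nilpotent endomorphism $x$ of $V$. We
write $\lambda = (\lambda_1 \ge \lambda_2 \ge \dots)$ for the partition of $n$
given by the sizes of the Jordan blocks of $x$. The {\em Springer fibre}
$\cB_x$ is the variety of complete flags of $x$--stable subspaces of $V$. By a
theorem of Spaltenstein (\cite{Spa}), every irreducible component of $\cB_x$
has dimension
$$
b(\lambda) = \sum_{i \ge 1} (i-1)\lambda_i .
$$
We say that two or more distinct components {\em meet in codimension one} if
their common intersection has dimension $b(\lambda)-1$. The {\em intersection
graph} $\Gamma_\lambda$ has the components of $\cB_x$ as vertices, and its
edges are the pairs of components that meet in codimension one.

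The partition $\lambda$ also determines a left cell representation of the
Hecke algebra of the symmetric group $S_n$, and this representation is encoded
by a graph with weighted edges, its $W$--graph. In \cite[\S 6.3]{KL},
D.~Kazhdan and G.~Lusztig conjectured that this graph is $\Gamma_\lambda$. In
its original form the conjecture gives every edge the weight one. That part of
it cannot hold, since T.~McLarnan and G.~Warrington found a larger weight in a
left cell of $S_{16}$, see \cite{MW}. Their example does not concern the
geometric content of the conjecture, namely that the edges of the $W$--graph
are the pairs of components meeting in codimension one. As far as we know this
has remained open, and the purpose of this paper is to disprove it.

We need just one fact about left cells. Two elements $y<w$ of a cell are
joined if $l(w)-l(y)$ is odd and the Kazhdan--Lusztig polynomial $P_{y,w}$ has
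degree $(l(w)-l(y)-1)/2$, where $l$ is the length function. So the graph of a
left cell is bipartite by definition.

In our main theorem we say that $\lambda$ {\em contains} the partition $\nu$
if $\lambda_i \ge \nu_i$ for all $i$.

\begin{Thm}\label{main}
Let $\lambda$ be a partition of $n$. Then: \\
{\em (1)} If $\lambda$ contains one of the partitions
$$
(4,4,2,2), \qquad (3,3,3,3,3,3), \qquad (6,6,6),
$$
then $\Gamma_\lambda$ contains a triangle. In particular, $\Gamma_\lambda$ is
not isomorphic to the graph of any left cell. \\
{\em (2)} If $\lambda$ contains $(4r,4r,2r,2r)$, where $r \ge 1$, then there
are $r+1$ components of $\cB_x$ that meet in codimension one. In particular,
$\Gamma_\lambda$ contains a complete graph on $r+1$ vertices.
\end{Thm}

Thus the conjecture fails for each $n \ge 12$, and it cannot be repaired by
changing the weights or the bijection between components and elements of a
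cell. By part (2) every finite graph is a subgraph of some $\Gamma_\lambda$.
The failure is also typical: we show in Theorem \ref{count} that
$\Gamma_\lambda$ is bipartite for at most $12n^2$ partitions of $n$.

One of our dimension counts has a parallel in the work of S.~M.~Goodwin and L.~Hille on ideals of
a Borel subalgebra, \cite{GH}. They regard a point as a filtered module,
compute the codimension of its orbit as the dimension of a group of
self-extensions, and use this to show that an explicit family of orbits is as
large as it can be. We regard a flag as a filtration of the $k[t]$--module
$V$. The filtrations in our main series of examples are given by a
presentation $f$ of a module $W$, together with a linear form on
$\Ext^1(W,W)$. The codimension of the orbit of $f$ equals $\dim \Ext^1(W,W)$,
so each $W$ contributes a family of the same dimension, and all of these
families give components. We then find their intersections by writing down
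curves. The examples with three columns and with three rows are built in a
similar way, but there it is quicker to count dimensions directly. No computer
calculation is involved.

\medskip

The configuration of the components of $\cB_x$ has been studied by a number of
authors; for instance it motivated the classification of orbits of Borel
subgroups by H.~B\"urgstein and W.~H.~Hesselink in \cite{BH}. For hooks and
for partitions with two rows, F.~Fung determined the pairwise intersections of
the components and matched them with Kazhdan--Lusztig theory, see \cite{Fung}.
Partitions with two columns were treated by A.~Melnikov and N.~G.~J.~Pagnon in
\cite{MP2} and by L.~Fresse in \cite{Fre}. For general $\lambda$, sufficient
conditions for an intersection in codimension one are given in \cite{MP1} and
\cite{PR}. Theorem \ref{main}(1) shows that the conjecture breaks down as soon
as three rows or three columns are allowed.

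The closest earlier work concerns a different conjecture of Kazhdan and
Lusztig, on the irreducibility of characteristic varieties in type $A$. It was
disproved by M.~Kashiwara and Y.~Saito in \cite{KS}. Later G.~Williamson found
by computer a counterexample inside a cell of $S_{12}$, see \cite{Wil}, and
M.~Lanini and P.~J.~McNamara gave a general way to move such examples into a
cell, see \cite{LM}. These results show that the basis of a Springer
representation given by the components can differ from the Kazhdan--Lusztig
basis. They are statements about bases rather than about the underlying
graphs, and our proofs do not use them.

Several ingredients of our examples are known from related settings. The
example of Kashiwara and Saito arises by doubling a one-parameter family of
modules, as is explained in \cite{GLS}, and we use the same device. The
varieties in Section \ref{sectext} are truncated versions of the conormal
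varieties of orbits in the loop Grassmannian, which appear in the work of
S.~Evens and I.~Mirkovi\'c, \cite{EM}. The use of lattices to describe
Springer fibres is standard, see for example \cite{MV}. The configuration of
three points and three lines in Section \ref{sectrows} comes from the web
studied by M.~Khovanov and G.~Kuperberg in \cite{KK} and by B.~Fontaine,
J.~Kamnitzer and G.~Kuperberg in \cite{FKK}.

\medskip

The paper is arranged as follows. Section \ref{sectprelim} contains two
reductions, one to partial flags and one to smaller partitions. In Section
\ref{sectext} we use $\Ext^1$ to construct components for the partition
$(2N,2N,N,N)$, and in Section \ref{sectdivisor} we study how they intersect.
Next, in Section \ref{sectfactor}, we obtain flags for rectangular partitions
from factorizations of matrix polynomials. This is applied to three columns in
Section \ref{sectcolumns} and to three rows in Section \ref{sectrows}. In the
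last section we complete the proof of Theorem \ref{main}, count the partitions
that it does not cover, and say what remains open.

\subsection*{Basic notation and references}

Varieties need not be irreducible, and the dimension of a constructible set is
that of its closure. We write $\Mat_d(R)$ for the ring of $d \times d$
matrices over $R$, and $\adj X$ for the adjugate of $X$. A scalar is
identified with the corresponding scalar matrix. We view $V$ as a module over
$k[t]$, or over $O = k[[t]]$, with $t$ acting as $x$.

The group of units of a finite dimensional $k$--algebra is open in that
algebra. Hence it is connected and has the same dimension as the algebra. This
applies in particular to the centralizer of $x$ in $\GL(V)$. Apart from
elementary algebraic geometry, the only result that we quote in the proofs is
Spaltenstein's theorem stated above.

\section{Preliminary results}\label{sectprelim}

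Let $d = (d_1,\dots,d_s)$ be a sequence of positive integers with sum $n$. A
{\em flag of type $d$} is a chain $0 = V_0 \subset V_1 \subset \dots \subset
V_s = V$ with $\dim V_i/V_{i-1} = d_i$. We say that an endomorphism {\em
lowers} the flag if it maps $V_i$ into $V_{i-1}$ for all $i$. Let $\cP_x(d)$
be the variety of flags of type $d$ that are lowered by $x$, and put
$$
e(d) = \sum_{i=1}^s \binom{d_i}{2}.
$$
Our first lemma allows us to work with any convenient family of such flags.

\begin{Lemma}\label{lemchart}
Let $\iota : Y \to \cP_x(d)$ be an injective morphism of varieties and let
$c = b(\lambda) - e(d)$. Then $\dim Y \le c$, and there is an injective map
$Y' \mapsto \hat Y'$ from the closed irreducible subsets of $Y$ of dimension
$c$ to the components of $\cB_x$. If two or more distinct subsets $Y'$ of this
kind have a common intersection of dimension at least $c-1$, then the
components $\hat Y'$ meet in codimension one.
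\end{Lemma}

\begin{proof}
Let $\pi$ be the projection from the variety of complete flags to the variety
of flags of type $d$. It is locally trivial, with irreducible fibres of
dimension $e(d)$. Every refinement of a flag lowered by $x$ is $x$--stable, so
$\pi^{-1}(\cP_x(d)) \subseteq \cB_x$. For a closed irreducible subset $Y'$ of
$Y$ we put $\hat Y' = \pi^{-1}(\overline{\iota(Y')})$. This is a closed
irreducible subset of $\cB_x$ of dimension $\dim Y' + e(d)$. Hence $\dim Y'
\le c$, and $\hat Y'$ is a component if $\dim Y' = c$.

Suppose that $Y'$ and $Y''$ have dimension $c$ and that $\hat Y' = \hat Y''$.
Then $\iota(Y')$ and $\iota(Y'')$ are dense constructible subsets of the same
irreducible variety. So their intersection $\iota(Y' \cap Y'')$ has dimension
$c$, and $Y' = Y''$. Finally, if $D$ is a closed irreducible subset of
dimension at least $c-1$ contained in each of the given subsets, then $\hat D$
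has dimension at least $b(\lambda)-1$ and is contained in each of the
corresponding components. As these components are distinct, their intersection
has dimension exactly $b(\lambda)-1$.
\end{proof}

The second lemma is a consequence of the inductive construction of the
components in \cite{Spa}. We include a proof.

\begin{Lemma}\label{lemgrow}
Suppose that $\lambda$ contains $\nu$. Then there is an injective map from the
vertices of $\Gamma_\nu$ to the vertices of $\Gamma_\lambda$, which sends any
set of components meeting in codimension one to a set with the same property.
\end{Lemma}

\begin{proof}
By induction we may assume that $\nu$ is obtained from $\lambda$ by removing a
single box, in row $i$ and column $j$ say. Then $b(\lambda) = b(\nu)+i-1$, and
$x$ has exactly $i$ Jordan blocks of size at least $j$. Let $\cH$ be the set
of hyperplanes in $V$ that contain $\im x + \ker x^{j-1}$ but do not contain
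$\ker x^j$. It is a nonempty open subset of a projective space of dimension
$i-1$.

Let $H = \ker \varphi$ be in $\cH$, and write $V$ as a direct sum of cyclic
submodules with chosen generators. The form $\varphi$ vanishes on the
generators of the summands of length less than $j$, and $\varphi(v) \ne 0$ for
the generator $v$ of some summand of length $j$. We replace each other
generator $v'$ by $v' - \varphi(v')\varphi(v)^{-1}v$. This gives a Jordan
basis in which $H$ is spanned by all basis vectors except $v$. It follows that
$x|_H$ has Jordan type $\nu$, and that the centralizer $C$ of $x$ acts
transitively on $\cH$.

Fix $H \in \cH$ and identify $\cB_{x|_H}$ with the set of flags in $\cB_x$
whose hyperplane is $H$. The stabilizer of $H$ in $C$ acts on $\cB_{x|_H}$
through the centralizer of $x|_H$, which is connected. So it preserves each
component of $\cB_{x|_H}$. Thus, if $S$ is a component or a nonempty
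intersection of components, then $C \cdot S$ maps onto $\cH$ and the fibres
are translates of $S$. Therefore
$$
\dim C \cdot S = \dim S + i - 1, \qquad
(C \cdot S) \cap (C \cdot S') = C \cdot (S \cap S')
$$
for all such $S$ and $S'$. If $S$ is a component, then $C \cdot S$ is
irreducible because $C$ is connected. The two formulas show that $S \mapsto
\overline{C \cdot S}$ has the required properties.
\end{proof}

\section{Components of a Springer fibre and $\Ext^1$}\label{sectext}

Let $N$ be a positive integer and let $R = O/t^NO$. In this section we study
the variety
$$
Z = \{ (f,g) \in \Mat_2(R) \times \Mat_2(R) \mid fg = 0 = gf \}
$$
over $k$. The connected group $G = \GL_2(R) \times \GL_2(R)$ acts on it by
$$
(p,q) \cdot (f,g) = (pfq^{-1}, qgp^{-1}).
$$
We first find the components of $Z$, and then show that they give components
of a Springer fibre.

By the theory of elementary divisors, the orbits of $G$ on the first factor
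$\Mat_2(R)$ are represented by the matrices
$$
f_{a,b} = \diag(t^a,t^b), \qquad N \ge a \ge b \ge 0.
$$
The cokernel of $f_{a,b}$ is the module $W_{a,b} = O/t^aO \oplus O/t^bO$. We
write
$$
E_{a,b} = \{ g \in \Mat_2(R) \mid (f_{a,b},g) \in Z \}.
$$
The next proposition is the analogue, for this action, of the codimension
formula in \cite[\S 3]{GH}.

\begin{Prop}\label{propext}
Let $W = W_{a,b}$. The orbit of $f_{a,b}$ has codimension $\dim \Ext^1_O(W,W)$
in $\Mat_2(R)$, and the vector space $E_{a,b}$ is dual to $\Ext^1_O(W,W)$.
\end{Prop}

\begin{proof}
Write $f = f_{a,b}$, and let $\tilde f$ be the matrix $\diag(t^a,t^b)$ over
$O$. Applying $\Hom_O(-,W)$ to the projective resolution
$$
0 \lra O^2 \overset{\tilde f}{\lra} O^2 \lra W \lra 0
$$
identifies $\Ext^1_O(W,W)$ with the quotient of $\Mat_2(O)$ by $\tilde f
\Mat_2(O) + \Mat_2(O) \tilde f$. This subspace contains $t^N\Mat_2(O)$, so
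$$
\Ext^1_O(W,W) \cong \Mat_2(R)/T, \quad \text{where } \;
T = f\Mat_2(R) + \Mat_2(R)f.
$$
The space $T$ is the image of the linear map $(p,q) \mapsto pf - fq$ on
$\Mat_2(R) \times \Mat_2(R)$. The kernel of this map is an algebra, whose
group of units is the stabilizer of $f$ in $G$. Hence the orbit of $f$ has
dimension $\dim T$, which proves the first claim.

The coefficient of $t^{N-1}$ in $\tr(hg)$ is a nondegenerate bilinear form in
$h,g \in \Mat_2(R)$. A matrix $g$ is orthogonal to $T$ for this form if and
only if $gf = 0$ and $fg = 0$. This proves the second claim.
\end{proof}

\begin{Defn}
For $N \ge a \ge b \ge 0$, let $Z_{a,b}$ be the closure in $Z$ of the set
$G \cdot (\{f_{a,b}\} \times E_{a,b})$.
\end{Defn}

\begin{Lemma}\label{lemdim}
{\em (a)} The varieties $Z_{a,b}$ are distinct and irreducible of dimension
$4N$. \\
{\em (b)} If $H$ is a closed subset of codimension one in $E_{a,b}$, then
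$G \cdot (\{f_{a,b}\} \times H)$ has dimension at least $4N-1$.
\end{Lemma}

\begin{proof}
The set $G \cdot (\{f_{a,b}\} \times E_{a,b})$ is irreducible. It maps onto
the orbit of $f_{a,b}$ with fibres isomorphic to $E_{a,b}$, so by Proposition
\ref{propext} its dimension is $\dim \Mat_2(R) = 4N$. Distinct orbits have
distinct closures, so the $Z_{a,b}$ are distinct. The set in (b) maps onto the
same orbit, and each fibre contains a translate of $H$.
\end{proof}

We now pass from $Z$ to a Springer fibre, by building filtrations whose
factors are free $R$--modules.

\begin{Prop}\label{propembed}
Let $x$ have Jordan type $(2N,2N,N,N)$. Then there are distinct components
$X_{a,b}$ of $\cB_x$, for $N \ge a \ge b \ge 0$, with the following property.
If two or more of the $Z_{a,b}$ have a common intersection of dimension at
least $4N-1$, then the corresponding $X_{a,b}$ meet in codimension one.
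\end{Prop}

\begin{proof}
We take $V = (O/t^{2N}O)^2 \oplus R^2$. For $u \in (O/t^{2N}O)^2$ let $\bar u$
be its image in $R^2$. Multiplication by $t^N$ induces an injective map $R^2
\to (O/t^{2N}O)^2$, which we write as $v \mapsto t^Nv$; so $t^N u = t^N \bar
u$. For $(f,g) \in Z$ we define submodules
$$
M_1 = \{ (t^Nv, fv) \mid v \in R^2 \}, \qquad
M_2 = \{ (u,w) \in V \mid \bar u = gw \}.
$$
Then $M_1 \cong R^2$, and the map $(u,w) \mapsto \bar u - gw$ shows that
$V/M_2 \cong R^2$. Since $gf = 0$, we have $M_1 \subseteq M_2$. If $(u,w) \in
M_2$, then $t^N(u,w) = (t^Ngw,0)$, and this lies in $M_1$ because $fg = 0$. So
$M_2/M_1$ is an $R$--module of dimension $2N$. Note also that $M_1$ determines
$f$ and that $M_2$ determines $g$.

Let $Z^\circ$ be the set of $(f,g) \in Z$ for which $M_2/M_1 \cong R^2$. This
condition says that $t^{N-1}$ has rank at least two on $M_2/M_1$, so $Z^\circ$
is open. It contains the point $(0,0)$, since there $M_1 = t^NR^2 \oplus 0$
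and $M_2 = t^NR^2 \oplus R^2$. For $(f,g) \in Z^\circ$ the subspaces
$$
t^jM_1, \qquad M_1 + t^jM_2, \qquad M_2 + t^jV \qquad (0 \le j \le N)
$$
form a flag of type $d = (2,\dots,2)$, with $3N$ steps, which is lowered by
$x$. These subspaces have constant dimension on $Z^\circ$, so we obtain an
injective morphism $Z^\circ \to \cP_x(d)$. We have $b(\lambda) - e(d) = 7N -
3N = 4N$.

Each $Z_{a,b}$ is stable under multiplication by nonzero scalars. The same is
therefore true of each irreducible component of an intersection of some of the
$Z_{a,b}$. All of these closed irreducible sets contain $(0,0)$, so they meet
$Z^\circ$ in dense open subsets. The proposition now follows from Lemma
\ref{lemdim}(a) and Lemma \ref{lemchart}, applied to the sets $Z_{a,b} \cap
Z^\circ$.
\end{proof}

\section{Components with a common divisor}\label{sectdivisor}

In this section we take $N = 2r$, where $r \ge 1$. Then $f_{r,r}$ is the
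scalar matrix $t^r$, and $E_{r,r} = t^r\Mat_2(R)$. The subgroup of pairs
$(p,p)$ in $G$ fixes $f_{r,r}$ and acts on $E_{r,r}$ by conjugation.

\begin{Thm}\label{thmclique}
Let $x$ have Jordan type $(4r,4r,2r,2r)$. Then the $r+1$ components
$X_{r+i,r-i}$, for $0 \le i \le r$, meet in codimension one.
\end{Thm}

\begin{proof}
Let $H$ be the set of matrices $t^r(\alpha + A)$, where $\alpha \in k$ and $A
\in \Mat_2(R)$ is nilpotent modulo $t$. Thus $H$ consists of the elements of
$E_{r,r}$ whose coefficient of $t^r$ has a repeated eigenvalue, and it is
closed of codimension one in $E_{r,r}$. By Lemma \ref{lemdim}(b) and
Proposition \ref{propembed}, it suffices to show that
\begin{equation}\label{eqlimit}
(t^r, t^r(\alpha + A)) \in Z_{r+i,r-i}
\end{equation}
for all such $\alpha$ and $A$, and for $0 \le i \le r$.

The matrices $A$ form an irreducible variety, in which those with $\det A
\notin t^2R$ are dense. As $Z_{r+i,r-i}$ is closed, we may assume that $A$ has
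this property. We lift $A$ to $\Mat_2(O)$ and put $\delta = \det A$ and $\tau
= \tr A$. Then $\delta/t$ is a unit of $O$ and $\tau \in tO$. In particular
$A$ is nonzero and nilpotent modulo $t$, so $O^2$ has a basis of the form $v,
Av$. After a conjugation we may therefore assume that $A = A_0$, where
$$
A_\beta = \begin{pmatrix} 0 & -\delta \\ 1 & \tau + \beta \end{pmatrix}
\qquad (\beta \in k).
$$
The matrix $tA_\beta^{-1} = (t/\delta) \adj A_\beta$ has entries in $O$ and is
polynomial in $\beta$. We define
$$
f_\beta = t^{r-i}A_\beta^{2i}, \qquad
g_\beta = t^{r-i}(tA_\beta^{-1})^{2i}(\alpha + A_\beta).
$$
Then $f_\beta g_\beta = g_\beta f_\beta = t^{2r}(\alpha + A_\beta)$. So, after
reduction modulo $t^N$, the map $\beta \mapsto (f_\beta,g_\beta)$ is a
morphism from the affine line to $Z$.

First let $\beta \ne 0$. Modulo $t$ the matrix $A_\beta$ has the eigenvalues
$0$ and $\beta$, so $A_\beta^{2i}$ is not divisible by $t$. Its determinant is
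$\delta^{2i}$, so its elementary divisors are $t^{2i}$ and $1$. Hence
$f_\beta$ lies in the orbit of $f_{r+i,r-i}$, and $(f_\beta,g_\beta) \in
Z_{r+i,r-i}$. It follows that $(f_0,g_0) \in Z_{r+i,r-i}$ as well.

Now $A^2 = \tau A - \delta = tu$, where $u = (\tau/t)A - \delta/t$. Modulo $t$
the matrix $u$ is the sum of a nilpotent matrix and a nonzero scalar, so $u
\in \GL_2(O)$. Therefore
$$
f_0 = t^ru^i, \qquad g_0 = t^ru^{-i}(\alpha + A).
$$
Acting with $(1,u^i) \in G$ we obtain \eqref{eqlimit}.
\end{proof}

\begin{Exmp}
Let $r = i = 1$, and take $\delta = -t$ and $\tau = 0$. Then $A_\beta(A_\beta
- \beta) = t$, and the curve in the proof is
$$
f_\beta = t + \beta A_\beta, \qquad
g_\beta = (t + \beta^2 - \beta A_\beta)(\alpha + A_\beta).
$$
The cokernel of $f_\beta$ is $O/t^2O$ for $\beta \ne 0$, and it splits into
two copies of $O/tO$ for $\beta = 0$.
\end{Exmp}

For $r=1$ Theorem \ref{thmclique} gives only an edge. We complete this edge to
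a triangle.

\begin{Prop}\label{proptwelve}
Let $x$ have Jordan type $(4,4,2,2)$. Then $X_{2,0}$, $X_{1,1}$ and $X_{1,0}$
form a triangle in $\Gamma_{(4,4,2,2)}$.
\end{Prop}

\begin{proof}
Here $N = 2$, and $X_{2,0}$ is joined to $X_{1,1}$ by Theorem \ref{thmclique}.
For the other two edges we again use Lemma \ref{lemdim}(b) and Proposition
\ref{propembed}. Let $g_\gamma = \diag(\gamma t,0)$ for $\gamma \in k$.

We have $f_{2,0} = \diag(0,1)$, and $E_{2,0} = \{\diag(h,0) \mid h \in R\}$
has dimension two. The pair $(\diag(\beta t,1),g_\gamma)$ lies in $Z_{1,0}$
for $\beta \ne 0$, and hence for $\beta = 0$. So $Z_{1,0}$ contains
$\{f_{2,0}\} \times H$, where $H$ is the line in $E_{2,0}$ formed by the
$g_\gamma$. Thus $X_{1,0}$ is joined to $X_{2,0}$.

Similarly, the pair $(\diag(t,t+\beta),g_\gamma)$ lies in $Z_{1,0}$ for $\beta
\ne 0$, and hence for $\beta = 0$. The conjugates of the matrices
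$\diag(\gamma,0)$ are dense among the singular matrices in $\Mat_2(k)$. So
$Z_{1,0}$ contains $(t,tX)$ for every singular $X \in \Mat_2(k)$. These
matrices $tX$ form a hypersurface in $E_{1,1} = t\Mat_2(k)$, so $X_{1,0}$ is
joined to $X_{1,1}$.
\end{proof}

\begin{Rem}
The triangle can be traced to the absence of a dense orbit. If we define $Z$
with $1 \times 1$ matrices and $N=2$, then one component consists of the pairs
$(\beta t,\gamma t)$, and on it the product $\beta\gamma$ is a nonconstant
invariant. A general point of $Z_{1,1}$ is, up to the action of $G$, a direct
sum of two such pairs. The component $Z_{2,0}$ meets $Z_{1,1}$ where the two
invariants agree, and $Z_{1,0}$ meets it where one of them vanishes.
\end{Rem}

\section{Flags from factorizations}\label{sectfactor}

Suppose that $x$ has $l$ Jordan blocks, all of size $m$. Then we may take $V =
k[t]^l/t^mk[t]^l$. We fix varieties $\cP_1,\dots,\cP_m$ of partial flags in
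$k^l$, and write $\cP$ for their product. Let $\cY$ be the variety of all
sequences $(F_j,A_j)_{1 \le j \le m}$, where $F_j \in \cP_j$, the matrix $A_j
\in \Mat_l(k)$ lowers $F_j$, and
\begin{equation}\label{eqfactor}
(t-A_1)(t-A_2)\cdots(t-A_m) = t^m.
\end{equation}
The group $\GL_l(k)$ acts on $\cY$. We identify $\cP$ with the closed subset
of $\cY$ on which all $A_j$ vanish.

\begin{Lemma}\label{lemfactor}
Let $c = \dim \cP$. Then $\dim \cY = c$. If $\cY$ contains three distinct
closed irreducible subsets of dimension $c$ whose pairwise intersections have
dimension at least $c-1$, then $\Gamma_\lambda$ contains a triangle.
\end{Lemma}

\begin{proof}
Given a point of $\cY$, put $Q_j = (t-A_1)\cdots(t-A_j)$ and $L_j =
Q_jk[t]^l$. By \eqref{eqfactor} we have
$$
k[t]^l = L_0 \supset L_1 \supset \dots \supset L_m = t^mk[t]^l.
$$
Division with remainder gives $k[t]^l = k^l \oplus (t-A_j)k[t]^l$.
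Consequently
\begin{equation}\label{eqdivision}
L_{j-1} = Q_{j-1}k^l \oplus L_j, \qquad
tQ_{j-1}v \equiv Q_{j-1}A_jv \pmod{L_j} \quad \text{for } v \in k^l.
\end{equation}
Consider the images in $V$ of the spaces $Q_{j-1}U + L_j$, where $1 \le j \le
m$ and $U$ runs through the members of $F_j$. By \eqref{eqdivision} they form
a flag that is lowered by $x$. Its type $d$ is obtained by concatenating the
types of $F_m,\dots,F_1$. So we have a morphism $\cY \to \cP_x(d)$.

This morphism is injective. Indeed, the flag determines the $L_j$, and
\eqref{eqdivision} shows that $Q_{j-1}$ and $L_j$ determine $A_j$. So all the
$A_j$ are determined by induction, and then so are the $F_j$. Finally we have
$b(\lambda) - e(d) = m\binom{l}{2} - e(d) = \dim \cP$, and Lemma
\ref{lemchart} applies.
\end{proof}

\section{Partitions with three columns}\label{sectcolumns}

In this section we take $l = 6$ and $m = 3$, and each $\cP_j$ is the variety
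of flags of type $(2,2,2)$ in $k^6$. So $\dim \cP = 36$. We construct points
of $\cY$ from points of the variety
$$
\cC = \{ (X,Y) \in \Mat_2(k) \times \Mat_2(k) \mid XY = YX, \; XY^2 = 0 \},
$$
on which $\GL_2(k)$ acts by simultaneous conjugation.

\begin{Lemma}\label{lemcommuting}
There are three distinct $\GL_2(k)$--stable closed irreducible subsets
$\cC_1,\cC_2,\cC_3$ of $\cC$ of dimension $4$, whose pairwise intersections
have dimension $3$.
\end{Lemma}

\begin{proof}
In this proof $B$ runs through the nilpotent matrices, $S$ through the
singular matrices, and $\alpha,\beta,\gamma$ through $k$. The first two sets
are irreducible, of dimensions $2$ and $3$ respectively. We put
$$
\cC_1 = \Mat_2(k) \times \{0\}, \qquad
\cC_2 = \overline{\{(\alpha + \beta B,\gamma B)\}}, \qquad
\cC_3 = \overline{\{(S,\gamma \adj S)\}}.
$$
These are stable irreducible subsets of $\cC$ of dimension $4$. They are
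distinct, because at a general point $Y$ is zero, nonzero nilpotent, and not
nilpotent, respectively. The pairs $(\alpha + B,0)$ lie in $\cC_1 \cap \cC_2$,
and the pairs $(S,0)$ lie in $\cC_1 \cap \cC_3$. Since $\adj B = -B$, the
pairs $(B,\gamma B)$ lie in $\cC_2 \cap \cC_3$. Each of these three families
has dimension $3$.
\end{proof}

\begin{Prop}\label{propcolumns}
The graph $\Gamma_{(3,3,3,3,3,3)}$ contains a triangle.
\end{Prop}

\begin{proof}
Write $k^6 = U_1 \oplus U_2 \oplus U_3$, with each $U_i$ a copy of $k^2$. For
$(X,Y) \in \cC$ we put
$$
\Delta = \{(v,v,v) \mid v \in k^2\}, \qquad
K_X = \Delta \oplus \{(v,0,Xv) \mid v \in k^2\}.
$$
Then $K_X$ is the kernel of the map $(v_1,v_2,v_3) \mapsto Xv_1 + (1-X)v_2 -
v_3$. We define three flags by their proper nonzero members:
$$
F_1 : U_1 \subset U_1 \oplus U_2, \qquad
F_2 : U_3 \subset U_2 \oplus U_3, \qquad
F_3 : \Delta \subset K_X.
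$$
To define the matrices $A_j$ we use
$$
a_3(z) = \begin{pmatrix}
0 & 1-z & z-1 \\ -z & 0 & z \\ z^2-z & z-z^2 & 0
\end{pmatrix} \in \Mat_3(k[z]),
$$
which satisfies
\begin{equation}\label{eqa}
a_3 \begin{pmatrix} 1 \\ 1 \\ 1 \end{pmatrix} = 0, \qquad
a_3 \begin{pmatrix} 1 \\ 0 \\ z \end{pmatrix} =
(z^2-z) \begin{pmatrix} 1 \\ 1 \\ 1 \end{pmatrix}, \qquad
(z,\,1-z,\,-1)\, a_3 = 0.
\end{equation}
Let $-a_1$ and $-a_2$ be the strictly upper and the strictly lower triangular
parts of $a_3$. Let $A_j \in \Mat_6(k)$ be the block matrix obtained from
$a_j$ by replacing each entry $h(z)$ with $h(X)Y$.

The matrices $A_1$ and $A_2$ lower $F_1$ and $F_2$ by their shape, and $A_3$
lowers $F_3$ by \eqref{eqa}, because $X$ and $Y$ commute. We have $A_1 + A_2 +
A_3 = 0$. Further, $a_2(0) = 0$, $a_1(0) = -a_3(0)$ and $a_3(0)^2 = 0$, so
every product $a_ia_j$ is divisible by $z$. Hence each block of $A_iA_j$ is a
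multiple of $XY^2 = 0$. Thus \eqref{eqfactor} holds, and we have defined a
point $y(X,Y)$ of $\cY$.

Consider the morphism
$$
\psi : \GL_6(k) \times \cC \lra \cY, \qquad (g,X,Y) \mapsto g \cdot y(X,Y).
$$
An element of $\GL_6(k)$ fixes $F_1$, $F_2$ and $\Delta$ if and only if it has
the form $\diag(p,p,p)$ with $p \in \GL_2(k)$, and this element sends $y(X,Y)$
to $y(pXp^{-1},pYp^{-1})$. The point $y(X,Y)$ determines $X$ through $K_X$,
and it determines $Y$ as the sum of the blocks of $A_3$ in positions $(1,2)$
and $(2,3)$. It follows that the nonempty fibres of $\psi$ are the orbits of a
free action of $\GL_2(k)$.

Therefore, for a nonempty $\GL_2(k)$--stable closed subset $\cC'$ of $\cC$,
the set $\psi(\GL_6(k) \times \cC')$ has dimension $32 + \dim \cC'$, and
forming this set commutes with intersections. By Lemma \ref{lemcommuting}, the
three irreducible constructible sets $\psi(\GL_6(k) \times \cC_i)$ have
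dimension $36$ and meet pairwise in dimension $35$. In particular their
closures are distinct, and Lemma \ref{lemfactor} gives the result.
\end{proof}

\section{Partitions with three rows}\label{sectrows}

We now take $l = 3$ and $m = 6$. For odd $j$ the flag $F_j$ is given by a line
$\ell_j$ in the projective plane $\Pp^2 = \Pp(k^3)$, and for even $j$ it is
given by a point $p_j$ of $\Pp^2$. So $\cP$ is the variety of configurations
$(\ell_1,p_2,\ell_3,p_4,\ell_5,p_6)$, and it has dimension $12$. We write
$z_1,z_2,z_3$ for the coordinates on $k^3$ and $e_{ij}$ for the elementary
matrices.

\begin{Prop}\label{proprows}
The graph $\Gamma_{(6,6,6)}$ contains a triangle.
\end{Prop}

\begin{proof}
We construct three subsets of $\cY$ as in Lemma \ref{lemfactor}. The first is
$Y_1 = \cP$. The second, $Y_2$, is defined by the following conditions: $p_2$
lies on $\ell_1$; the matrix $A_1 = -A_2$ vanishes on $\ell_1$ and has image
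in $p_2$; and $A_3 = \dots = A_6 = 0$. Then $A_1^2 = 0$, so \eqref{eqfactor}
holds. The set $Y_2$ is a line bundle over the irreducible hypersurface $\{p_2
\in \ell_1\}$ of $\cP$. Hence it is closed and irreducible of dimension $12$,
and $\dim Y_1 \cap Y_2 = 11$.

For the third subset, let $u_1,\dots,u_6$ be nonzero scalars and put
$$
(B_1,\dots,B_6) =
(u_1e_{12},\, u_2e_{13},\, u_3e_{23},\, u_4e_{21},\, u_5e_{31},\, u_6e_{32}).
$$
Reading indices modulo $6$, we have $B_j^2 = 0 = B_jB_{j+1}$. For $\varepsilon
\in k$ let $A_j = \varepsilon(B_j - B_{j+1})$. Then
$$
t(t-A_j) = (t - \varepsilon B_j)(t + \varepsilon B_{j+1}), \qquad
(t + \varepsilon B_j)(t - \varepsilon B_j) = t^2,
$$
and multiplying the six equations on the left gives \eqref{eqfactor}. Each
matrix $B_j - B_{j+1}$ is nilpotent of rank one. We let $\ell_j$ be its kernel
for odd $j$, and $p_j$ its image for even $j$. Explicitly,
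$$
\begin{array}{lll}
\ell_1 : u_1z_2 = u_2z_3, \quad & \ell_3 : u_3z_3 = u_4z_1, \quad &
\ell_5 : u_5z_1 = u_6z_2, \\[2pt]
p_2 = [u_2 : -u_3 : 0], \quad & p_4 = [0 : u_4 : -u_5], \quad &
p_6 = [-u_1 : 0 : u_6].
\end{array}
$$
This defines a point $y(u,\varepsilon)$ of $\cY$. Let $Y_3$ be the closure of
the set of all $\GL_3(k)$--translates of these points, and let $D$ be the
closure of the set of translates of the points $y(u,0)$. Both sets are
irreducible, and $D \subseteq Y_1 \cap Y_3$. Note that $p_2 \notin \ell_1$ at
the point $y(u,\varepsilon)$, since $u_1u_3 \ne 0$.

\smallskip
\noindent {\em Claim 1.} $\dim Y_2 \cap Y_3 \ge 11$.

Put $u_2 = 1$ and $u_j = \eta w_j$ for $j \ne 2$, where the $w_j$ are fixed
nonzero scalars. The resulting curve $\eta \mapsto y(u,\varepsilon)$ extends
to $\eta = 0$. There we have $A_2 = -A_1 = \varepsilon e_{13}$, the other
$A_j$ vanish, and the configuration is
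$$
\begin{array}{lll}
\ell_1 : z_3 = 0, \quad & \ell_3 : w_3z_3 = w_4z_1, \quad &
\ell_5 : w_5z_1 = w_6z_2, \\[2pt]
p_2 = [1 : 0 : 0], \quad & p_4 = [0 : w_4 : -w_5], \quad &
p_6 = [-w_1 : 0 : w_6].
\end{array}
$$
Let $D_0 \subseteq \cP$ be the set of translates of these configurations. The
four ratios $w_3/w_4$, $w_4/w_5$, $w_5/w_6$ and $w_6/w_1$ are arbitrary
nonzero scalars, so $D_0$ has the following description. We choose three
points $q_1,q_2,q_3$ that are not collinear, and put $\ell_1 = q_1q_2$ and
$p_2 = q_1$. Then we choose lines $\ell_3$ through $q_2$ and $\ell_5$ through
$q_3$ that are not sides of this triangle, and points $p_4$ on $q_2q_3$ and
$p_6$ on $q_3q_1$ that are not vertices.

These choices form a variety of dimension $6+4$. The configuration determines
the triangle, because $q_1 = p_2$, $q_2 = \ell_1 \cap \ell_3$ and $q_3 =
q_2p_4 \cap \ell_5$. Hence $\dim D_0 = 10$. As $\varepsilon$ is arbitrary,
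$Y_3$ contains the restriction of the line bundle $Y_2$ to $D_0$, and the
claim follows.

\smallskip
\noindent {\em Claim 2.} $\dim Y_1 \cap Y_3 \ge 11$ and $\dim Y_3 = 12$.

Taking $\varepsilon = 0$ above shows that $D_0 \subseteq D$. We have $p_2 \in
\ell_1$ on the closure of $D_0$, but not at the points $y(u,0)$. So this
closure is a proper subset of the irreducible variety $D$, and $\dim D \ge
11$. In turn $D$ is a proper closed subset of the irreducible variety $Y_3$,
since $y(u,1) \notin \cP$. Thus $\dim Y_3 \ge 12$, and equality holds by Lemma
\ref{lemfactor}.

\smallskip
The point $y(u,1)$ lies in neither $Y_1$ nor $Y_2$, so the three subsets are
distinct. The proposition now follows from Lemma \ref{lemfactor}.
\end{proof}

\section{Partitions with a bipartite intersection graph}

We first put together the results of the previous sections.

\begin{proof}[Proof of Theorem \ref{main}]
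For the three partitions listed in (1), triangles are given by Propositions
\ref{proptwelve}, \ref{propcolumns} and \ref{proprows}. For the partition
$(4r,4r,2r,2r)$, the components required in (2) are given by Theorem
\ref{thmclique}. By Lemma \ref{lemgrow} both statements pass to all larger
partitions. The graph of a left cell is bipartite, so it contains no triangle.
\end{proof}

The number of partitions of $n$ grows faster than any polynomial in $n$. Our
final theorem therefore shows that Theorem \ref{main} applies to almost all
nilpotent conjugacy classes.

\begin{Thm}\label{count}
{\em (a)} There are at most $12n^2$ partitions $\lambda$ of $n$ for which
$\Gamma_\lambda$ contains no triangle. \\
{\em (b)} For each $r \ge 1$, there are at most $(n+1)^{4r+2}$ partitions
$\lambda$ of $n$ for which $\Gamma_\lambda$ contains no complete graph on
$r+1$ vertices.
\end{Thm}

\begin{proof}
(a) Suppose that $\Gamma_\lambda$ contains no triangle, and let $\lambda'$ be
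the transpose of $\lambda$. By Theorem \ref{main}(1) we have $\lambda_3 \le 5$
and $\lambda'_3 \le 5$, and either $\lambda_4 \le 1$ or $\lambda_2 \le 3$. The
last condition is equivalent to $\lambda'_4 \le 1$. A partition of $n$ with
$\lambda_4 \le 1$ is determined by its first three parts, so at most $6n^2$
partitions satisfy $\lambda_4 \le 1$ and $\lambda_3 \le 5$. The same bound
holds for their transposes.

(b) By Theorem \ref{main}(2), a partition as in the statement has $\lambda_4 <
4r$. It is therefore determined by the lengths of its first three rows and its
first $4r-1$ columns.
\end{proof}

\begin{Rem}
We leave three questions open. We have not decided the conjecture for all the
partitions counted in the proof of Theorem \ref{count}(a), and we do not claim
that $12$ is the least value of $n$ for which it fails. Also, our theorem
shows that $\Gamma_\lambda$ can have edges which are not edges of the
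$W$--graph; we do not know whether every edge of the $W$--graph is an edge of
$\Gamma_\lambda$.
\end{Rem}

\begin{thebibliography}{99}

\bibitem{BH} H.~B\"urgstein and W.~H.~Hesselink, {\em Algorithmic orbit
classification for some Borel group actions}, Compositio Math.\ {\bf 61}
(1987), 3--41.

\bibitem{EM} S.~Evens and I.~Mirkovi\'c, {\em Characteristic cycles for the
loop Grassmannian and nilpotent orbits}, Duke Math.\ J.\ {\bf 97} (1999),
109--126.

\bibitem{FKK} B.~Fontaine, J.~Kamnitzer and G.~Kuperberg, {\em Buildings,
spiders, and geometric Satake}, Compos.\ Math.\ {\bf 149} (2013), 1871--1912.

\bibitem{Fre} L.~Fresse, {\em A unified approach on Springer fibers in the
hook, two-row and two-column cases}, Transform.\ Groups {\bf 15} (2010),
285--331.

\bibitem{Fung} F.~Y.~C.~Fung, {\em On the topology of components of some
Springer fibers and their relation to Kazhdan--Lusztig theory}, Adv.\ Math.\
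{\bf 178} (2003), 244--276.

\bibitem{GLS} C.~Geiss, B.~Leclerc and J.~Schr\"oer, {\em Semicanonical bases
and preprojective algebras}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) {\bf 38}
(2005), 193--253.

\bibitem{GH} S.~M.~Goodwin and L.~Hille, {\em Prehomogeneous spaces for Borel
subgroups of general linear groups}, arXiv:math/0603710 (2006).

\bibitem{KS} M.~Kashiwara and Y.~Saito, {\em Geometric construction of crystal
bases}, Duke Math.\ J.\ {\bf 89} (1997), 9--36.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, {\em Representations of Coxeter groups
and Hecke algebras}, Invent.\ Math.\ {\bf 53} (1979), 165--184.

\bibitem{KK} M.~Khovanov and G.~Kuperberg, {\em Web bases for $sl(3)$ are not
dual canonical}, Pacific J.\ Math.\ {\bf 188} (1999), 129--153.

\bibitem{LM} M.~Lanini and P.~J.~McNamara, {\em Singularities of Schubert
varieties within a right cell}, SIGMA {\bf 17} (2021), Paper No.~070.

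\bibitem{MW} T.~J.~McLarnan and G.~S.~Warrington, {\em Counterexamples to the
0--1 conjecture}, Represent.\ Theory {\bf 7} (2003), 181--195.

\bibitem{MP1} A.~Melnikov and N.~G.~J.~Pagnon, {\em On intersections of
orbital varieties and components of Springer fiber}, J.\ Algebra {\bf 298}
(2006), 1--14.

\bibitem{MP2} A.~Melnikov and N.~G.~J.~Pagnon, {\em Reducibility of the
intersections of components of a Springer fiber}, Indag.\ Math.\ (N.S.)
{\bf 19} (2008), 611--631.

\bibitem{MV} I.~Mirkovi\'c and M.~Vybornov, {\em On quiver varieties and
affine Grassmannians of type $A$}, C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 336}
(2003), 207--212.

\bibitem{PR} N.~G.~J.~Pagnon and N.~Ressayre, {\em Adjacency of Young tableaux
and the Springer fibers}, Selecta Math.\ (N.S.) {\bf 12} (2006), 517--540.

\bibitem{Spa} N.~Spaltenstein, {\em The fixed point set of a unipotent
transformation on the flag manifold}, Indag.\ Math.\ {\bf 38} (1976),
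452--456.

\bibitem{Wil} G.~Williamson, {\em A reducible characteristic variety in type
$A$}, in: Representations of reductive groups, Progr.\ Math.\ {\bf 312},
Birkh\"auser, 2015, 517--532.

\end{thebibliography}

\end{document}
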